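\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ocM}{\overline{\mathcal{M}}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oJ}{\overline{J}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tx}{\widetilde{x}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\sRHom}{R\mathcal{H}om}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\Rlim}{Rlim}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
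\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title[Cohomological dimension of moduli spaces of curves]{Cohomological dimension of moduli spaces of curves in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of smooth curves of genus $g$ has cohomological dimension $g-2$ for quasi-coherent sheaves over $\ZZ[1/2]$, and over every field of characteristic different from $2$. With marked points the dimension is $g-1$. We deduce the expected bounds for the standard partial compactifications.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Cohomological dimension and Looijenga's conjecture}
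For $2g-2+n>0$, write $\cM_{g,n}\subset\ocM_{g,n}$ for the stacks of smooth and stable pointed curves over $\ZZ$, and $M_{g,n}\subset \oM_{g,n}$ for their coarse spaces. A subscript $R$ indicates base change to a ring $R$. The \emph{cohomological dimension} of a scheme $Y$ is
$$
\cd(Y)=\sup\{\,j \mid H^j(Y,F)\neq 0 \text{ for some quasi-coherent sheaf } F\,\}.
$$
Looijenga conjectured that $M_{g,\CC}$ is a union of $g-1$ affine open sets, and in particular that its cohomological dimension is at most $g-2$ (see~\cite{FL,Mon,FP}). Roth and Vakil, who work over an arbitrary field, proposed related conjectures for pointed curves and for partial compactifications~\cite{RV}. The question studied here is: \emph{does the bound $g-2$ hold in characteristic $p$, and does it hold over the integers?} Four kinds of arguments have been brought to bear on this circle of problems.
\begin{enumerate}
\item \emph{Explicit models and modular forms} give affine stratifications and affine covers of $M_{g,\CC}$ of the expected length for $g\leq 5$~\cite{FoL,FoP}.
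\item \emph{Stratifications by loci of covers of $\PP^1$} show that complete subvarieties of $M_g$ have dimension at most $g-2$, over $\CC$~\cite{Dia} and in every characteristic~\cite{Loo}. Strata of this kind need not be affine~\cite{AM}, so they do not control $\cd$.
\item \emph{Exhaustion functions} built from flat surfaces allowed Mondello to bound the Dolbeault cohomological dimension of $\cM_{g,\CC}$ by $2g-2$~\cite{Mon}.
\item \emph{The topology of mapping class groups}~\cite{Harer} gives the lower bounds $\cd(M_{g,\CC})\geq g-2$, due to Fullarton--Putman~\cite{FP}, and $\cd(M_{g,n,\CC})\geq g-1$ for $n\geq1$, due to Brendle--Broaddus--Putman~\cite{BBP}.
\end{enumerate}
We answer the question away from the prime $2$.

\begin{theorem}\label{thm:main}
Let $R$ be a non-zero ring in which $2$ is invertible. Then
$$
\cd(M_{g,R})=g-2 \quad (g\geq 2),\qquad \cd(M_{g,n,R})=g-1\quad (g\geq 1,\ n\geq 1).
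$$
\end{theorem}

Let $\oM_{g,n}^{\leq s}$ be the open set of stable curves with at most $s$ components of geometric genus $0$, introduced in~\cite{GV}. Let $M^{\rm rt}_{g,n}$ and $M^{\rm ct}_{g,n}$ be the loci of curves with rational tails and of compact type. The following bounds are those predicted by the conjectures of~\cite{RV}.

\begin{corollary}\label{cor:partial}
For $R$ as above and $g\geq 2$, we have
$$
\cd(\oM^{\leq s}_{g,n,R})\leq g-1+s,\qquad \cd(M^{\rm rt}_{g,n,R})\leq g-2+n,\qquad \cd(M^{\rm ct}_{g,n,R})\leq 2g-3+n.
$$
The last bound is attained if $R$ is $\ZZ[1/2]$ or a field of odd characteristic.
\end{corollary}

\subsubsection*{Earlier results}
For $R=\CC$ and $g\leq 5$, Theorem~\ref{thm:main} follows from~\cite{FoP,FP,BBP}. In characteristic $p$ and arbitrary genus, the closest published result we know is Looijenga's bound on complete subvarieties~\cite{Loo}, which the theorem recovers for odd $p$. Cohomological dimension can change under reduction modulo $p$, so a statement over $\CC$ does not determine its value in a given characteristic. Nor do statements over fields determine the value over $\ZZ[1/2]$: the complement of the origin of the special fiber in $\mathbb{A}^1_{\ZZ_p}$ has affine fibers and cohomological dimension $1$.

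\subsubsection*{Scope and remaining questions}
The proof uses double covers in an essential way and does not apply in characteristic $2$. It produces no affine open cover, so we do not prove Looijenga's conjecture in its strong form.

\subsubsection*{The strategy}
Let $(C,x)$ be a pointed curve of genus $g$, let $\tC\to C$ be a connected \'etale double cover with involution $\iota$, and let $\tx$ be a lift of $x$. The multiples of $\tx-\iota\tx$ have height proportional to the cotangent class $\psi$ at $x$. They all lie in one family of relative dimension $g-1$, the Prym family. This forces negative powers of $\psi$ to have no cohomology above degree $g-1$, up to corrections at the boundary. The mechanism is an algebraic counterpart of the period foliations of Grushevsky--Krichever~\cite{GK}. The Prym section does not see the components of a stable curve away from $x$, and we treat these by induction. We now state the two steps.

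\subsection{Amplitude of Abel--Jacobi ideals}\label{ssec:introamp}
Fix an odd prime $p$, and put $k=\overline{\mathbb{F}}_p$. For a complex $K$, we write $K\leq a$ (resp.\ $K\geq a$) if its cohomology vanishes in degrees $>a$ (resp.\ $<a$). Tensor products are derived, and $Q^\vee$ is the derived dual of a perfect complex $Q$.

Let $S$ be a smooth connected projective $k$-variety, $\partial$ a simple normal crossings divisor on it, and $S^\circ=S\setminus\partial$.

\begin{definition}
A family $\cT$ of perfect complexes on $S$ has \emph{amplitude $\leq q$} if there is a vector bundle $G$ on $S$ with the following property. For every morphism $\rho\colon S\to B$ to a projective scheme, every perfect complex $Q$ and every integer $b$,
$$
R\rho_*(Q\otimes G)\leq b\quad\Longrightarrow\quad R\rho_*(Q\otimes T)\leq b+q\ \text{ for all } T\in\cT .
$$
\end{definition}

This is a version for families of the notions of partial positivity of Arapura~\cite{Ara} and Totaro~\cite{Tot}. An ideal of $\cO_S$ is \emph{monomial} if it is locally generated by monomials in equations of the components of $\partial$. A sequence of ideals \emph{defines} a closed set with ideal $\mathfrak z$ if each term contains a power of $\mathfrak z$, and each power of $\mathfrak z$ contains almost all terms.

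A \emph{stable curve over $(S,\partial)$} will mean a stable pointed curve $C\to S$ which is smooth over $S^\circ$, and whose nodes have smoothing parameters that are squares of monomials up to units. We single out one marking $x$. Let $\psi$ be the cotangent line at $x$, and let $\kappa=\langle\omega_{\log},\omega_{\log}\rangle$ be the Deligne pairing. The bundle $\psi$ is nef, and $\kappa$ is pulled back from an ample class on the moduli space~\cite{Cor}.

A \emph{rooted cover} of $C$ is a double cover of $C|_{S^\circ}$ with connected fibers, branched at most at the markings other than $x$, together with a section $\tx$ above $x$. Its \emph{Prym dimension} is the difference of the two genera. At each $z\in S$ it has a limit $\tC_z\to C_z$ as an admissible cover. Its \emph{open set} $U\subset S$ is the locus where $\tx$ and $\iota\tx$ lie on the same irreducible component of $\tC_z$.

\begin{theorem}\label{thm:amp}
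Let $C$ be a stable curve over $(S,\partial)$.
\begin{enumerate}
\item There are integers $a_m$ and monomial ideals $J_m$, for $m\gg0$, such that the $J_m$ define the locus of singular fibers and the family $\{J_m\otimes\psi^{a_m}\otimes\kappa^{-m}\}$ has amplitude $\leq 0$.
\item Given a rooted cover with Prym dimension $q$ and open set $U$, there are monomial ideals $I_N$ defining $S\setminus U$ such that the family $\{I_N^\vee\otimes\psi^{-2N^2}\}$ has amplitude $\leq q$.
\end{enumerate}
\end{theorem}

\subsection{Induction along the boundary}
We apply Theorem~\ref{thm:amp} to the boundary strata in the special fiber of a finite cover of $\ocM_{g,n}$ over the Witt vectors of $k$. Monomial ideals on a stratum extend canonically to the germ of the ambient scheme along it. This lets us use a double cover of a single component of a stable curve, although that cover exists only on the stratum. It also lets us pass from characteristic $p$ to mixed characteristic. Each step of the induction costs a Prym dimension, and these add up to at most $g-1$ (Proposition~\ref{pr:induction}).

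Sections~\ref{sec:amp} and~\ref{sec:AJ} prove Theorem~\ref{thm:amp}, and Section~\ref{sec:ind} carries out the induction. Section~\ref{sec:end} deduces the upper bounds, and proves the lower bounds in characteristic $p$ using the hyperelliptic locus.

\section{Amplitude and toroidal modifications}\label{sec:amp}

This section gives a criterion for amplitude and a uniform vanishing theorem which replaces Kawamata--Viehweg vanishing in characteristic $p$. We keep the pair $(S,\partial)$, put $d=\dim S$, and fix an ample line bundle $A$ on $S$.

\subsection{A criterion}
A single vector bundle has amplitude $\leq0$. If $\cT$ and $\cT'$ have amplitudes $\leq q$ and $\leq q'$, with bundles $G$ and $G'$, then the products $T\otimes T'$ have amplitude $\leq q+q'$, with bundle $G\otimes G'$.

\begin{lemma}\label{lem:criterion}
If there is an $m$ such that $R\Gamma(S,T\otimes A^l)\leq q$ for all $T\in\cT$ and $l\geq m$, then $\cT$ has amplitude $\leq q$.
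\end{lemma}

\begin{proof}
Resolve the structure sheaf of the diagonal of $S\times S$ by sums of bundles $A^{-l_i}\boxtimes A^{-l_i}$, placed in degree $-i$, and keep the terms with $i\leq 2d$. The groups $\mathrm{Ext}^{2d+1}$ between coherent sheaves on $S\times S$ vanish, so the diagonal is a direct summand of this finite complex. Tensor the complex with $A^{-c}\boxtimes A^{c}$, where $c=m+\max l_i$; this does not change the diagonal. It follows that $Q\otimes T$ is a summand of an iterated extension of the complexes
$$
Q\otimes A^{-c-l_i}\otimes_k R\Gamma(S,T\otimes A^{c-l_i})[i],\qquad 0\leq i\leq 2d .
$$
So we may take $G=\bigoplus_i A^{-c-l_i}$.
\end{proof}

\subsection{Uniform vanishing}
A \emph{toroidal modification} $f\colon Y\to S$ is a sequence of blow-ups of boundary strata. Then $\Delta=f^{-1}(\partial)_{\rm red}$ has simple normal crossings and supports an $f$-ample divisor. Moreover $\Omega^1_Y(\log\Delta)=f^*\Omega^1_S(\log\partial)$, so $\omega_{Y/S}=\cO(f^*\partial-\Delta)$. For any non-zero monomial ideal $I$ there is such a $Y$ with $I\cO_Y=\cO(-Z)$ invertible~\cite{Gow}. If $I$ is integrally closed, then toric vanishing and Grothendieck duality give
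\begin{equation}\label{eq:toric}
Rf_*\cO(-Z)=I,\qquad Rf_*\,\omega_{Y/S}(Z)=I^\vee .
\end{equation}
The next proof follows Fujita's use of the Cartier operator~\cite{Fuj}.

\begin{proposition}\label{pr:fujita}
For every vector bundle $G$ on $S$ there is an $m$ such that
$$
H^j\big(Y,P\otimes f^*(G\otimes A^l)\big)=H^j\big(Y,\omega_{Y/S}\otimes P\otimes f^*(G\otimes A^l)\big)=0
$$
for all $j>0$, all $l\geq m$, all toroidal modifications $f\colon Y\to S$ and all nef line bundles $P$ on $Y$.
\end{proposition}

\begin{proof}
Call a $\QQ$-divisor $H$ on $Y$ \emph{$m$-positive} if its fractional part is supported on $\Delta$ and $H-mf^*A$ is ample. We claim that for each $j>0$ and each $G$ there is an $m$ such that $H^j(Y,f^*G(\lfloor H\rfloor))=0$ for all $Y$ and all $m$-positive $H$. This is clear for $j>d$, and we use descending induction on $j$.

Write $\Omega^i=f^*\Omega^i_S(\log\partial)$. Choose $m\geq0$ which works for all the $\Omega^i$ in all degrees $>j$. If $H$ is $m$-positive, so is $pH$. We have $\lfloor pH\rfloor=p\lfloor H\rfloor+B$ with $0\leq B\leq (p-1)\Delta$. By the Cartier isomorphism and~\cite[Lemma 3.3]{Hara}, the Frobenius push-forward of the de Rham complex $\Omega^\bullet(\lfloor pH\rfloor)$ has cohomology sheaves $\Omega^i(\lfloor H\rfloor)$.

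Suppose that $H^j(\Omega^d(\lfloor pH\rfloor))=0$. By the Hodge spectral sequence and the choice of $m$, the hypercohomology of this complex vanishes in degree $d+j$. In the conjugate spectral sequence, the term $H^j(\Omega^d(\lfloor H\rfloor))$ receives no differential, and its outgoing differentials land in groups that vanish by the choice of $m$. Hence this term is zero. Serre vanishing gives $H^j(\Omega^d(\lfloor p^eH\rfloor))=0$ for $e\gg0$, so the claim holds for $G=\Omega^d_S(\log\partial)$. A general $G$ is a quotient of a sum of bundles $\Omega^d_S(\log\partial)\otimes A^{-c}$, and we apply the induction hypothesis to the kernel. This proves the claim.

By adding multiples of $f^*\partial$, we find $f$-ample divisors $E_+$ and $E_-$ supported on $\Delta$, whose coefficients are all positive and all negative respectively. For $l>m$ and small rational $\epsilon>0$, the divisors $P+lf^*A+\epsilon E_\pm$ are $m$-positive. Their integral parts are $P+lf^*A$ and $P+lf^*A-\Delta$. The proposition follows from the claim for $G$ and $G(\partial)$.
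\end{proof}

\begin{proposition}\label{pr:sections}
Let $f\colon Y\to S$ range over all toroidal modifications, and $P$ over all nef line bundles on $Y$.
\begin{enumerate}
\item The family $\{Rf_*P\}$ has amplitude $\leq0$. In particular, so does the family of nef line bundles on $S$.
\item Let $\oJ\to S$ be a projective morphism with fibers of dimension $\leq q$, and let $\Theta$ be very ample on $\oJ$. Let $s$ range over all $S$-morphisms $Y\to\oJ$. Then the family $\{Rf_*(\omega_{Y/S}\otimes P\otimes s^*\Theta^{-1})\}$ has amplitude $\leq q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Proposition~\ref{pr:fujita} and Lemma~\ref{lem:criterion}.

For (2), let $\epsilon\colon\oJ\to\PP^e\times S$ be the embedding given by $\Theta$. Apply Beilinson's resolution of the diagonal of $\PP^e$~\cite{Bei} to $\epsilon_*\Theta^{-e-1}$, and twist by $\cO(e)$. This exhibits $\epsilon_*\Theta^{-1}$ as an iterated extension of complexes
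$$
\cO(e-i)\boxtimes Q_i[i],\qquad 0\leq i\leq e,
$$
where $Q_i$ is the derived direct image of a coherent sheaf on $\oJ$. Thus $Q_i\leq q$, and $Q_i$ is represented by a finite complex of vector bundles in degrees $\leq q$. These complexes do not depend on $(Y,P,s)$.

The map $\cO(-1)\to\epsilon_*\Theta^{-1}$ and the counit $L\epsilon^*\epsilon_*\to\mathrm{id}$ show that $s^*\Theta^{-1}$ is a direct summand of $L(\epsilon s)^*\epsilon_*\Theta^{-1}$. Now apply Proposition~\ref{pr:fujita} to the terms of the $Q_i$ and to the nef bundles $P\otimes s^*\Theta^{e-i}$, and conclude by Lemma~\ref{lem:criterion}.
\end{proof}

\section{Abel--Jacobi sections and compactified Pryms}\label{sec:AJ}

Here we prove Theorem~\ref{thm:amp}. Its ideals arise from resolving the multiples of an Abel--Jacobi section. Toroidal resolutions of such sections were constructed in~\cite{AP,HMPPS}. We give a direct argument which also identifies the pull-back of the polarization.

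\subsection{The ideals}
We treat two cases together.
\begin{enumerate}
\item[(a)] Put $\cS=S$, $\tC=C$ and $\cL=\omega_{\log}(-\chi x)$, where $\chi=\deg\omega_{\log}$.
\item[(b)] Given a rooted cover, let $\cS$ be the closure of $S^\circ$ in the stack of admissible double covers of fibers of $C$ with a lift of $x$~\cite{ACV}. It is proper and quasi-finite over $S$, and an isomorphism over $S^\circ$, so its coarse space is $S$. Let $\tC\to\cS$ be the universal cover, and put $\cL=\cO(\tx-\iota\tx)$.
\end{enumerate}
In both cases $\cL$ has relative degree $0$. The class $\theta=-\langle\cL,\cL\rangle$ equals $\chi^2\psi-\kappa$ in case (a), and $2\psi$ in case (b).

For $z\in S$, orient the dual graph of $\tC_z$ and let $\mathbf d$ be the multidegree of $\cL$. The smoothing parameter $t_e$ of an edge $e$ is that of the node of $C$ below it, or a square root of it. So it is a monomial up to a unit. For $N\geq1$, let $\mathcal I_N$ be the integral closure of the ideal generated at $z$ by the monomials
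\begin{equation}\label{eq:gens}
\prod_e t_e^{\lfloor c_e^2\rfloor},
\end{equation}
where $c$ ranges over the $1$-chains with coefficients in $\frac12\ZZ$ and boundary $N\mathbf d$. Generization contracts the edges for which $t_e$ becomes a unit, and every such chain on the contracted graph lifts. So these stalks form a monomial ideal on $S$.

\subsection{Semistable limits}
A torsion-free sheaf $F$ of rank $1$ and degree $0$ on a nodal curve is called \emph{semistable} if $\deg F_W\geq -k_W/2$ for every subcurve $W$. Here $F_W$ is the torsion-free quotient of $F|_W$, and $k_W$ is the number of nodes joining $W$ to its complement.

\begin{lemma}\label{lem:dvr}
Consider a nodal curve over a strictly henselian discrete valuation ring, with smooth generic fiber and with nodes of thickness $\ell_e$. Let $L$ be a line bundle on it of degree $0$ and multidegree $\mathbf d$. On the minimal resolution, choose a vertical divisor $V$ maximizing $2L\cdot V+V^2$. Then $L(V)$ pushes forward to a flat family of semistable sheaves, without higher direct images, and
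$$
2L\cdot V+V^2=\min_c\sum_e\lfloor c_e^2\rfloor\,\ell_e,
$$
where $c$ ranges over the $\frac12\ZZ$-valued chains with boundary $\mathbf d$.
\end{lemma}

\begin{proof}
The maximum exists, because the intersection form is negative definite modulo the special fiber and $L$ has degree $0$. Comparing $V$ with $V\pm W$ gives $|\deg_WL(V)|\leq k_W/2$ for every subcurve $W$ of the resolved fiber. In particular, the degree on any chain of exceptional curves is $0$ or $\pm1$. By~\cite[\S\S3--4]{EP}, a line bundle with this property pushes forward to a flat family of torsion-free sheaves with no higher direct image, and semistability is preserved.

We now work on the dual graph of the resolved fiber. Chains with boundary $\mathbf d$ are constant along the subdivided edges, so we may assume that all $\ell_e$ are $1$. Let $\sigma$ be the coboundary of $V$, viewed as an integer function on the vertices. Then $L(V)$ has multidegree $\mathbf d-\partial\sigma$, and for any $c$ as above
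$$
2L\cdot V+V^2=\sum_e(2c_e\sigma_e-\sigma_e^2)\leq\sum_e\lfloor c_e^2\rfloor .
$$
Indeed, $2c_e\sigma_e-\sigma_e^2=c_e^2-(c_e-\sigma_e)^2$ is an integer. Equality holds if $|c_e-\sigma_e|\leq\frac12$ for all $e$. By the integral max-flow min-cut theorem and the inequalities above, the multidegree of $L(V)$ is the boundary of a chain $\tau$ with values in $\{0,\pm\frac12\}$. We take $c=\sigma+\tau$.
\end{proof}

\subsection{The compactified Jacobian and Prym}
Let $\Sigma\subset\tC$ be the reduced preimage of the markings, and put $M=\omega(\Sigma)$ and $H=\omega(2\Sigma)$. The bundle $H$ is relatively ample, and
$$
\chi(F_W\otimes M)=\deg F_W+k_W/2+\tfrac12\deg_WH .
$$
So $F$ is semistable in our sense exactly when $F\otimes M$ is slope semistable for $H$.

Simpson's construction~\cite{Sim}, valid in characteristic $p$ by~\cite{Lan}, gives a moduli space which is projective over $\cS$ and whose geometric points are S-equivalence classes of such sheaves. It carries a relatively ample line bundle whose pull-back to a family $F$ is $\det R\Gamma(F\otimes u)$. Here $u$ is a positive multiple of
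$$
h(m)[M\otimes H^l]-h(l)[M\otimes H^m],\qquad l\gg m\gg0,
$$
and $h(t)=(t+\frac12)\deg H$ is the Hilbert polynomial (see~\cite[\S8.1]{HL}). Since $2M-H=\omega$, we have
\begin{equation}\label{eq:u}
\operatorname{rk}u=-2r,\qquad c_1(u)=-r\,\omega
\end{equation}
for some $r>0$.

Let $\oJ\to S$ be the coarse space of the closure of the following family over $S^\circ$: the Jacobian in case (a), and the kernel of $1+\iota^*$ on the Jacobian in case (b). Replacing $u$ by a multiple and twisting by a power of $A$, we obtain a very ample line bundle $\Theta$ on $\oJ$, and we may assume $r\geq1$. The bundle $\cL^N$ defines a section $s_N\colon S^\circ\to\oJ$.

\begin{lemma}\label{lem:fibres}
In case (b), the fibers of $\oJ\to S$ have dimension at most $q$.
\end{lemma}

\begin{proof}
A point of the fiber at $z$ is represented by a semistable limit $F_0$ of line bundles $F$ with $\iota^*F\simeq F^\vee$. Then $\iota^*F_0$ and $F_0^\vee$ are semistable limits of the same family, so they are S-equivalent. The polystable representative $F_1$ of the point therefore satisfies $\iota^*F_1\simeq F_1^\vee$.

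Write $F_1=\nu_*F'$, where $\nu\colon C'\to\tC_z$ normalizes the nodes at which $F_1$ is not free and $F'$ is a line bundle. This set of nodes is $\iota$-invariant. If $B$ is its preimage, then $F'\otimes\iota^*F'\simeq\cO(-B)$. There are finitely many choices of nodes and of multidegree. For each choice, the possible $F'$ lie in one coset of the kernel of $1+\iota^*$ on $\mathrm{Pic}^0(C')$. The tangent space of this kernel is the anti-invariant part $H^1(C',\cO)^-$. It is a quotient of $H^1(\tC_z,\cO)^-$, which has dimension $q$.
\end{proof}

\begin{proposition}\label{pr:height}
There is a class $\xi\in\mathrm{Pic}(S)_\QQ$, independent of $N$, with the following property. If $f\colon Y\to S$ is a toroidal modification with $\mathcal I_N\cO_Y=\cO(-Z_N)$, then $s_N$ extends to a morphism $Y\to\oJ$, and numerically
$$
s_N^*\Theta\equiv r\,(N^2f^*\theta-Z_N)+f^*\xi .
$$
\end{proposition}

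\begin{proof}
Let $Y'$ be the normalization of the closure of the graph of $s_N$ in $Y\times_S\oJ$. We first prove the formula on $Y'$. Up to the fixed twist by $A$, the bundles $s_N^*\Theta$ and $\det R\Gamma(\cL^N\otimes u)$ are identified over $S^\circ$. By Grothendieck--Riemann--Roch and~\eqref{eq:u}, the second has class $rN^2\theta+c_1(\det R\Gamma(u))$.

We compare them along a prime divisor of $Y'$. After extending its valuation ring, we may lift to $\cS$ and apply Lemma~\ref{lem:dvr} to $L=\cL^N$. We may take $V$ effective. The lattice given by $s_N^*\Theta$ is $\det R\Gamma(L(V)\otimes u)$, and its index relative to $\det R\Gamma(L\otimes u)$ is
$$
\chi\big(V,L(V)\otimes u\big)=-2r\Big(L\cdot V+\frac{V^2-\omega\cdot V}{2}\Big)-r\,\omega\cdot V=-r\,(2L\cdot V+V^2).
$$
By Lemma~\ref{lem:dvr}, this is $-r$ times the order of $\mathcal I_N$. This proves the formula on $Y'$.

The bundle $s_N^*\Theta$ is ample relative to $Y'\to Y$, and the formula shows that it is numerically a pull-back from $Y$. So $Y'\to Y$ is finite and birational, hence an isomorphism.
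\end{proof}

\subsection{Proof of Theorem~\ref{thm:amp}}
Choose $c$ such that both $cA+\xi/r$ and $cA-\xi/r$ are ample.

In case (a), the line bundle $N^2f^*\theta-Z_N+cf^*A$ is nef by Proposition~\ref{pr:height}. By~\eqref{eq:toric} and Proposition~\ref{pr:sections}(1), the family $\{\mathcal I_N\otimes\psi^{\chi^2N^2}\otimes\kappa^{-N^2}\}$ has amplitude $\leq0$. Let $\delta$ be the pull-back to $S$ of the boundary divisor of the moduli stack. Put $J_m=\mathcal I_m(-m\delta)$ and $a_m=\chi^2m^2$. Since $\mathcal I_m$ is the unit ideal away from $\delta$, the $J_m$ define the support of $\delta$. The bundle $\kappa^{m^2-m}(-m\delta)$ is nef for $m\gg0$, and tensoring with it gives part (1).

In case (b), put $I_N=\mathcal I_N$. The line bundle
$$
P=s_N^*\Theta+Z_N-2N^2f^*\psi+cf^*A\equiv(1-1/r)\,s_N^*\Theta+f^*(cA+\xi/r)
$$
is nef, and $Rf_*(\omega_{Y/S}\otimes P\otimes s_N^*\Theta^{-1})=I_N^\vee\otimes\psi^{-2N^2}\otimes A^c$ by~\eqref{eq:toric}. The amplitude bound follows from Lemma~\ref{lem:fibres} and Proposition~\ref{pr:sections}(2).

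It remains to check that the $I_N$ define $S\setminus U$. On $U$ we have $\mathbf d=0$, so $I_N$ is the unit ideal there. Let $z\notin U$, and let $e_0$ be the number of nodes of $\tC_z$. For any chain with boundary $N\mathbf d$, the edges with coefficient at least $N/e_0$ in absolute value connect the vertex of $\tx$ to that of $\iota\tx$; otherwise some cut would carry a total flow less than $N$. The product of the $t_e$ over these edges vanishes on $S\setminus U$ near $z$, because smoothing all of them puts $\tx$ and $\iota\tx$ on one component. So every monomial~\eqref{eq:gens} lies in the $\lfloor N^2/e_0^2\rfloor$-th power of the ideal of $S\setminus U$. The powers of an ideal on $S$ are cofinal with their integral closures, and part (2) follows. \qed

\section{Induction on boundary strata}\label{sec:ind}

In this section $g,n\geq1$, and $\Lambda$ is the ring of Witt vectors of $k$. We construct a convenient cover of $\ocM_{g,n,\Lambda}$, set up localization along its strata, and prove the main inductive statement.

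\subsection{A cover with simple normal crossings}
Let $X$ be smooth and projective over $\Lambda$, with a relative simple normal crossings divisor $D$. By a \emph{stratum} we mean a connected component $S$ of the intersection of the special fiber $X_k$ with some components of $D$, possibly none. The remaining components cut out its boundary $\partial S$. A subset of $S$ is \emph{combinatorial} if it is a union of interiors of strata.

\begin{lemma}\label{lem:cover}
There is such a pair $(X,D)$ with a finite surjective morphism $X\to\ocM_{g,n,\Lambda}$ satisfying the following.
\begin{enumerate}
\item At each point, the nodes of the curve correspond to the components of $D$ through the point. Each smoothing parameter is a fixed even power of the equation of that component, up to a unit.
\item Over each stratum $S$, normalizing the persistent nodes gives a disjoint union of stable pointed curves $C_v\to S$, indexed by the vertices $v$ of a stable graph.
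\item The $2$-torsion of the Jacobian of each $C_v$ is constant over $S^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the fundamental group of a genus $g$ surface with $n$ punctures; it is free. The oriented components of a multicurve give distinct conjugacy classes in $\Pi$, and there are finitely many multicurves up to the mapping class group. Conjugacy classes in a free group are separated by finite $2$-groups~\cite[\S I.4]{LS}. So a deep enough quotient $\overline\Pi$ of $\Pi$ by its lower exponent-$2$ central series separates the oriented components of every multicurve, and surjects onto $H_1(\Pi,\ZZ/2)$.

Teichm\"uller structures of level $\overline\Pi$ form a finite \'etale cover of $\cM_{g,n,\Lambda}$~\cite{DM,BP}. The $|\overline\Pi|$-th powers of Dehn twists act trivially on it. By purity, it extends to a finite \'etale cover $\mathcal X$ of the stack of $|\overline\Pi|$-th roots of the branches of the boundary~\cite{MO}. The three properties for $\mathcal X$ can be checked over $\CC$, by specialization of tame fundamental groups. There the level structure labels the branches of the nodes by distinct conjugacy classes of $\overline\Pi$. Hence boundary components have no self-intersections, and monodromy along a stratum fixes all half-edges. Property (3) holds because this $2$-torsion is a subquotient of $H_1(\Pi,\ZZ/2)$.

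Finally, we replace $\mathcal X$ by a scheme as in~\cite[proof of Theorem 2.1]{KV}. That construction gives a finite flat cover as a general complete intersection in a product of projective bundles over $\mathcal X$, disjoint from the points with non-trivial stabilizer. We perform it on the special fiber, where Bertini's theorem makes it transverse to all strata, and lift the equations to $\Lambda$.
\end{proof}

We fix such an $X$. For a stratum $S$, each $C_v$ is a stable curve over $(S,\partial S)$ of some type $(g_v,n_v)$ with $n_v\geq1$, and $S\to\prod_v\oM_{g_v,n_v,k}$ is finite. If a component $D_e$ of $D$ contains $S$, then $\cO(-D_e)|_S$ is nef, since a multiple of it is the sum of the two cotangent classes at the node. We write $t^+=\max(t,0)$.

The next lemma sorts curves by the component carrying a chosen marking. The same decomposition underlies Keel's contraction~\cite{Keel}.

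\begin{lemma}\label{lem:decomp}
Let $v$ be a vertex of a stratum $S$, and let $x$ be a marking of $C_v$. There is a combinatorial open set $U\supset S^\circ$ and a partition $U=T_1\sqcup\dots\sqcup T_s$ into combinatorial sets, with each $T_1\cup\dots\cup T_i$ closed in $U$, such that every $T=T_i$ has the following properties.
\begin{enumerate}
\item The closure of $T$ is a stratum $S'$. Its graph is obtained by replacing $v$ by a graph with vertices $v_0,w_1,\dots,w_l$, where $v_0$ carries $x$.
\item $T$ is the locus in $S'$ where $C_{v_0}$ is smooth.
\item $U\cap S'$ is the open set of a rooted cover of $C_{v_0}$, whose Prym dimension $q_0$ satisfies
$$
q_0+\sum_j(g_{w_j}-1)^+\leq(g_v-1)^+ .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
If $g_v\geq1$, a non-zero $2$-torsion section, rigidified along $x$, gives an \'etale rooted cover of $C_v$. If $g_v=0$, we take the rooted cover branched at two other markings. In both cases the Prym dimension is $(g_v-1)^+$. Let $U$ be the open set of this cover.

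For $z\in U$, call the component of $C_{v,z}$ containing $x$ the \emph{root}. Let $S'\subset S$ be the stratum through $z$ cut out by the nodes of $C_{v,z}$ that lie on the root. Let $T\subset S'$ be the locus where the corresponding curve $C_{v_0}$ is smooth. The restriction of the admissible cover to $C_{v_0}$ is connected at $z$, hence over all of $T$. With its point $\tx$ it has no automorphisms, so it defines a rooted cover of $C_{v_0}$. Its admissible limits are restrictions of those of the cover of $C_v$, so its open set is $U\cap S'$. In particular $T\subset U$. Every point of $T$ gives the same $S'$, so these sets $T$ partition $U$.

Consider the dimension of the moduli space of the normalized root with its special points. It is constant on $T$ and strictly smaller on $(U\cap S')\setminus T$. Ordering the $T_i$ by this dimension gives the closedness statement.

Finally, at a general point of $S'$, the space $H^1(\tC_v,\cO)^-$ surjects onto the sum of the corresponding spaces for $v_0,w_1,\dots,w_l$. By Riemann--Hurwitz, the summand for $w_j$ has dimension at least $(g_{w_j}-1)^+$. This gives the inequality in (3).
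\end{proof}

\subsection{Localization along strata}
For a stratum $S$, let $\cA_S$ be the restriction of the sheaf of rings $\cO_X$ to the topological space $S$. We work in the derived category of all $\cA_S$-modules. As $S$ is noetherian of finite dimension, $R\Gamma(S,-)$ commutes with homotopy colimits. For a perfect complex $Q$ over $\cA_S$, we write $Q|_S=Q\otimes_{\cA_S}\cO_S$.

A monomial ideal $I\subset\cO_S$ has a canonical lift $\widetilde I\subset\cA_S$, generated by the same monomials in the equations of the components of $D$. The lift is perfect and $\widetilde I|_S=I$, as one sees from the Taylor resolution. Let $Z\subset S$ be closed and combinatorial, and let $I_N$ be a decreasing sequence of monomial ideals defining it. We put
$$
E_Z=\hocolim_N\,(\cA_S/\widetilde I_N)^\vee,\qquad E_{S\setminus Z}=\hocolim_N\,\widetilde I_N^{\,\vee}.
$$
These complexes do not depend on the sequence. Locally, they are the restrictions to $S$ of the local cohomology complex of $\cO_X$ along the lifted closed set and of the derived direct image of $\cO$ from its complement. For $T=Z\setminus Z'$ locally closed and combinatorial, put $E_T=E_Z\otimes E_{S\setminus Z'}$. The usual rules for local cohomology apply: $E_T$ depends only on $T$, we have $E_T\otimes E_{T'}=E_{T\cap T'}$, and for $T'$ closed in $T$ there is an exact triangle
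\begin{equation}\label{eq:triangle}
E_{T'}\to E_T\to E_{T\setminus T'} .
\end{equation}

Now let $S'\subset S$ be a smaller stratum, and let $\fa\subset\cA_S$ be the lift of its ideal. Extension by zero identifies complexes over $\cA_{S'}$ with complexes over $\cA_S$ supported on $S'$. Write $E'_T$ for the complexes defined as above on $S'$. The lifts of a closed combinatorial set $Z\subset S$ and of $Z\cap S'\subset S'$ have the same zero locus modulo $\fa$. Therefore
\begin{equation}\label{eq:restrict}
E_{S'}\otimes E_T=E_{S'}\otimes E'_{T\cap S'},\qquad (\cA_S/\fa)\otimes E_T=(\cA_S/\fa)\otimes E'_{T\cap S'} .
\end{equation}

\subsection{The induction}
For a complex $K$ of $\cA_S$-modules, define the complex of abelian groups
$$
\Phi(K)=\RHom\big(\cO_X(*D),K\big)=\Rlim_m\RHom\big(\cO_X(mD),K\big).
$$
We will bound $\Phi(K)$ from below. Lower bounds are preserved by extensions, by homotopy colimits of sequences and by derived limits.

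\begin{definition}
Let $\cV$ be a set of vertices of a stratum $S$, and let
$$
\rho\colon S\to B=\prod_{v\notin\cV}\oM_{g_v,n_v,k}
$$
be the moduli map. A complex $K$ of $\cA_S$-modules has \emph{type $(\cV,a)$} if there is a vector bundle $G$ on $S$ such that, for every perfect complex $Q$ over $\cA_S$ and every $b$,
$$
R\rho_*(Q|_S\otimes G)\leq b\quad\Longrightarrow\quad\RHom(Q,K)\geq-a-b .
$$
\end{definition}

\begin{proposition}\label{pr:induction}
If $K$ has type $(\cV,a)$, then $\Phi(K)\geq-a-\sum_{v\in\cV}(g_v-1)^+$.
\end{proposition}

\begin{proof}
We use induction on $\sum_{v\in\cV}(2g_v-2+n_v)$. If $\cV$ is empty, then $\rho$ is finite. So we may take $Q=\cO_X(mD)$ and $b=0$ for every $m$, and the result follows.

Otherwise, choose $v\in\cV$ and apply Lemma~\ref{lem:decomp}. Put $K_U=\sRHom(E_U,K)$. Since $U\supset S^\circ$, we have $E_U\otimes\cO_X(*D)=\cO_X(*D)$, so $\Phi(K_U)=\Phi(K)$. For a monomial ideal $I$ with zero set $S\setminus U$, we have
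$$
(\cA_S/\widetilde I)^\vee\otimes K_U=\sRHom\big((\cA_S/\widetilde I)\otimes E_U,K\big)=0 ,
$$
and so $E_{S\setminus U}\otimes K_U=0$. By~\eqref{eq:triangle}, $K_U$ is an iterated extension of the complexes $K'=E_T\otimes K_U$ for $T=T_1,\dots,T_s$.

Fix one such $T$, with $S'$, $v_0$, $w_j$ and $q_0$ as in Lemma~\ref{lem:decomp}. The complex $K'$ is supported on $S'$. Put $\cV'=(\cV\setminus\{v\})\cup\{w_1,\dots,w_l\}$. It is enough to show that
\begin{equation}\label{eq:claim}
K'\text{ has type }(\cV',a+q_0).
\end{equation}
Indeed, the induction parameter drops by $2g_{v_0}-2+n_{v_0}>0$, and Lemma~\ref{lem:decomp}(3) then gives the required bound for each $\Phi(K')$.

\smallskip
\emph{Vanishing on $S'$.} Apply Theorem~\ref{thm:amp} to $C_{v_0}\to S'$ and its rooted cover. We get ideals $J_m$ defining $S'\setminus T$ and ideals $I_N$ defining $S'\setminus U$. Passing to subsequences, we may assume that both sequences decrease and that each $\kappa^m$ descends to the coarse moduli space. The family of complexes
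$$
(J_m\otimes\psi^{a_m}\otimes\kappa^{-m})\otimes(I_N^\vee\otimes\psi^{-2N^2})\otimes P,\qquad P\text{ a nef line bundle on }S',
$$
has amplitude $\leq q_0$, say with bundle $G_0$. Put $G'=G|_{S'}\otimes G_0$, where $G$ is the bundle attached to $K$.

The moduli map for $\cV'$ is $\rho'\colon S'\to B\times\oM_{g_{v_0},n_{v_0},k}$. Let $Q$ be perfect over $\cA_{S'}$, with $R\rho'_*(Q|_{S'}\otimes G')\leq b$. Since $\kappa$ is ample on the second factor, Serre vanishing gives an $m_0$ such that
$$
R\rho_*(Q|_{S'}\otimes G'\otimes\kappa^m)\leq b\qquad\text{for }m\geq m_0 .
$$
As $\psi$ is nef, the definition of amplitude yields
\begin{equation}\label{eq:key}
R\rho_*\big(Q|_{S'}\otimes J_m\otimes I_N^\vee\otimes P\otimes G\big)\leq b+q_0
\end{equation}
for $m\geq m_0$, for $2N^2\geq a_m$, and for every nef line bundle $P$ on $S'$.

\smallskip
\emph{Passing to $K'$.} By~\eqref{eq:restrict}, $E_T=E_{S'}\otimes E'_T$ is the homotopy colimit over $m$ and $i$ of the duals of $\widetilde J_m\otimes\cA_S/\fa^i$. Hence
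$$
\RHom(Q,K')=\hocolim_{m}\,\hocolim_{i}\ \RHom\big(Q\otimes\widetilde J_m\otimes(\cA_S/\fa^i)\otimes E_U,\,K\big).
$$
The sheaf $\cA_S/\fa^i$ has a finite filtration with quotients $L\otimes\cA_S/\fa$. Here $L=\cO(-\sum n_eD_e)$, where $n_e\geq0$ and the $D_e$ cut out $S'$ in $S$. In particular $L|_{S'}$ is nef. By~\eqref{eq:restrict} again, such a quotient contributes
$$
\Rlim_N\RHom(Q_N,K),\qquad Q_N=Q\otimes\widetilde J_m\otimes\widetilde I_N^{\,\vee}\otimes L\otimes\cA_S/\fa .
$$
The extension by zero of $Q_N$ is perfect over $\cA_S$, being locally the tensor product of a finite free complex with the Koszul complex of $\fa$. Its restriction $Q_N|_S$ is the push-forward from $S'$ of $Q|_{S'}\otimes J_m\otimes I_N^\vee\otimes L|_{S'}$. By~\eqref{eq:key} and the type of $K$, we have $\RHom(Q_N,K)\geq-a-b-q_0$ whenever $m\geq m_0$ and $2N^2\geq a_m$. This bound survives the limit over $N$, the extensions, and the colimits over $i$ and $m$. So~\eqref{eq:claim} holds with the bundle $G'$.
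\end{proof}

\section{Upper and lower bounds}\label{sec:end}

We now prove Theorem~\ref{thm:main} and Corollary~\ref{cor:partial}. We use two standard facts. If $Y'\to Y$ is affine, then $\cd(Y')\leq\cd(Y)$. Equality holds for a finite surjective morphism of noetherian schemes~\cite[Proposition 1.1]{Hart}.

\subsection{The upper bounds}
Let $g,n\geq1$, and let $X$ be as in Lemma~\ref{lem:cover}, of relative dimension $d$. Let $F$ be a line bundle on $X$, and let $\Lambda_\infty=\Lambda[1/p]/\Lambda$. The complex
$$
K=F^{-1}\otimes\omega_{X/\Lambda}\otimes_\Lambda\Lambda_\infty[d]
$$
is supported on $X_k$. On each connected component $S$ of $X_k$, it is a colimit of iterated extensions of $F^{-1}\otimes\omega_S[d]$. The graph of $S$ has a single vertex $v$. By Serre duality on $S$, the complex $K$ has type $(\{v\},0)$, with $G=F|_S$. So $\Phi(K)\geq-(g-1)$ by Proposition~\ref{pr:induction}. On the other hand, Grothendieck duality gives
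$$
H^{-j}\big(\Phi(K)\big)=\mathrm{Hom}_\Lambda\big(H^j(X\setminus D,F),\Lambda_\infty\big).
$$
As $\Lambda_\infty$ is an injective cogenerator, $H^j(X\setminus D,F)=0$ for $j>g-1$.

Every coherent sheaf on $X\setminus D$ is a quotient of a sum of such line bundles. Descending induction on $j$ gives $\cd(X\setminus D)\leq g-1$, and hence $\cd(M_{g,n,\Lambda})\leq g-1$. This holds for every odd $p$. By flat base change, $\cd(M_{g,n,\ZZ[1/2]})\leq g-1$. The same bound follows for $R$, since $M_{g,n,R}$ is affine over $M_{g,n,\ZZ[1/2]}$.

For $n=0$ and $g\geq2$, let $\pi\colon C\to B$ be the universal curve over the scheme of curves with level $4$ structure, over $\ZZ[1/2]$ or over a field. Put $c=\cd(B)$. The Leray spectral sequence gives $H^{c+1}(C,\pi^*F\otimes\omega_\pi)=H^c(B,F)$ for every quasi-coherent $F$. Therefore, over these bases,
\begin{equation}\label{eq:plusone}
\cd(M_{g,1})\geq\cd(M_g)+1,
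\end{equation}
and so $\cd(M_{g,R})\leq g-2$.

\subsection{The lower bounds}
Passing to the algebraic closure of a residue field, we may assume that $R$ is an algebraically closed field. In characteristic $0$, the lower bounds are the theorems of~\cite{FP,BBP} recalled in the introduction. In characteristic $p$, it suffices to treat $R=k$ and $g\geq2$.

\begin{proposition}\label{pr:lower}
We have $\cd(M_{g,k})\geq g-2$.
\end{proposition}

\begin{proof}
Let $\cM_g[2]$ be the stack of smooth curves over $k$ with a symplectic level $2$ structure. Its stabilizers are $2$-groups, so its quasi-coherent cohomology can be computed on its coarse space, which is finite over $M_{g,k}$. It is enough to show that $H^{g-2}(\cM_g[2],\omega)\neq0$, where $\omega$ is the canonical bundle.

Hyperelliptic curves with ordered branch points $(\infty,0,1,b_4,\dots,b_{2g+2})$ form a smooth closed substack $\mathcal H_g\subset\cM_g[2]$ of codimension $g-2$. Define top forms on these loci by $\alpha_1=d\log b_4$ and
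$$
\alpha_g=\alpha_{g-1}\wedge d\log s\wedge d\log u,\qquad s=b_{2g+1}-b_{2g},\qquad u=\frac{b_{2g+2}-b_{2g}}{s}.
$$
Let $\gamma_g\in H^{g-2}(\cM_g[2],\omega)$ be the Gysin image of $\alpha_g$. We show that $\gamma_g\neq0$ by induction, starting from $\gamma_2=\alpha_2$.

For $g\geq3$, the collision of the last three branch points determines a splitting of the level structure. Let $\mathcal N$ be the union of $\cM_g[2]$ and the corresponding open boundary divisor $\Delta\simeq\cM_{g-1,1}[2]\times\cM_{1,1}[2]$. The closure of $\mathcal H_g$ in $\mathcal N$ is smooth. It meets $\Delta$ transversally along $\mathcal W\times\cM_{1,1}[2]$, where $\mathcal W$ is the section over $\mathcal H_{g-1}$ given by the last Weierstrass point. On this closure, $s$ is the square of the smoothing parameter up to a unit, and $u$ restricts to the Legendre coordinate of the elliptic tail.

Thus $\alpha_g$ has a simple pole along $\Delta$, with residue $\pm2\,\alpha_{g-1}\wedge d\log u$, and $\gamma_g$ lifts to a Gysin class $\overline\gamma\in H^{g-2}(\mathcal N,\omega(\Delta))$. Taking the residue along $\Delta$, and then the trace along $\cM_{g-1,1}[2]\to\cM_{g-1}[2]$, sends $\overline\gamma$ to $\pm2\,\gamma_{g-1}\boxtimes d\log u\neq0$. So $\overline\gamma\neq0$.

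The Cartier operator commutes with Gysin maps and fixes $\alpha_g$, so it fixes $\overline\gamma$. Its $e$-th iterate on $\omega(\Delta)$ factors through the inclusion $\omega(\Delta)\subset\omega(p^e\Delta)$. Hence $\overline\gamma$ remains non-zero in $H^{g-2}(\mathcal N,\omega(p^e\Delta))$ for every $e$. The colimit of these groups is $H^{g-2}(\cM_g[2],\omega)$, so $\gamma_g\neq0$.
\end{proof}

By~\eqref{eq:plusone}, we get $\cd(M_{g,1,k})\geq g-1$. To add further markings, let $B$ be the level $4$ cover of $M_{g,n,k}$, and put $c=\cd(B)$. Let $\eta$ be a non-trivial $2$-torsion line bundle on its universal curve, rigidified along the first marking. Since $p\neq2$, it is canonically trivial on the formal neighborhood of this marking.

Let $\pi\colon C^\circ\to B$ be the complement of the markings in the universal curve. It is affine over $B$ and finite over $M_{g,n+1,k}$. The residue at the first marking is an $\cO_B$-linear map $\pi_*(\omega_\pi\otimes\eta)\to\cO_B$. It is surjective, because $H^1(\omega\otimes\eta)=0$ on every complete fiber. As $H^c(B,-)$ is right exact, $H^c(C^\circ,\pi^*F\otimes\omega_\pi\otimes\eta)$ surjects onto $H^c(B,F)$. So $\cd(M_{g,n+1,k})\geq\cd(M_{g,n,k})$, and Theorem~\ref{thm:main} is proved. \qed

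\subsection{Proof of Corollary~\ref{cor:partial}}
For the upper bounds we may take $R=\ZZ[1/2]$, and pass to a finite cover of $\ocM_{g,n}$ by a scheme. The locus of curves with dual graph $\Gamma$ has the same cohomological dimension as $\prod_vM_{g_v,n_v}$. Every coherent sheaf on this product is a quotient of a sum of external products of line bundles. By the K\"unneth formula, Theorem~\ref{thm:main} and the affineness of $M_{0,n}$, this dimension is at most $\sum_v(g_v-1)^+$.

The locus is \'etale locally cut out by $|E(\Gamma)|$ equations. So cohomology with supports in it vanishes above degree
$$
\sum_v(g_v-1)^++|E(\Gamma)|=g-1+\#\{v\mid g_v=0\}.
$$
The long exact sequences of local cohomology give the first bound. A curve of compact type has at most $g-2+n$ rational components, and for $n\geq1$ a curve with rational tails has at most $n-1$. The same argument then gives the other two bounds; for $n=0$ we have $M^{\rm rt}_g=M_g$.

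In characteristic $p$, the curves of $p$-rank $0$ form a complete subvariety of $M^{\rm ct}_{g,n,k}$ of dimension $2g-3+n$~\cite{FvdG}. So the last bound is attained over fields of odd characteristic, and hence over $\ZZ[1/2]$. \qed

\end{document}
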